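\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\F{{\bf F}}\def\O{\mathscr O}
\def\HH{\mathbb H}\def\X{\mathfrak X}\def\m{\mathfrak m}
\def\sC{\mathscr C}\def\sE{\mathscr E}\def\sF{\mathscr F}\def\sG{\mathscr G}
\def\sK{\mathscr K}\def\sL{\mathscr L}\def\sM{\mathscr M}\def\sN{\mathscr N}
\def\sP{\mathscr P}\def\sI{\mathscr I}
\def\R{{\rm R}}\def\rg{{\rm R}\Gamma}\def\eps{\varepsilon}
\def\GL{{\rm GL}}\def\Ext{{\rm Ext}}\def\Hom{{\rm Hom}}
\def\eet{{\rm \acute et}}

\begin{document}
\title[The first Drinfeld covering and Scholze's functor]
{Integral $p$-adic \'etale cohomology of the first Drinfeld covering
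and the mod $p$ Jacquet--Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Q_p$ be finite, of ramification index $e$, and assume $p>6en^3$.
We compute Scholze's mod $p$ Jacquet--Langlands functor for $\GL_n(K)$ at tame
level, on all admissible representations and in all degrees. For generic
characters the answer depends only on the restriction to $\GL_n(\O_K)$, and is
a derived mod $p$ form of the correspondence between cuspidal types. We also
prove a vanishing theorem for the integral $p$-adic \'etale cohomology of the
first Drinfeld covering in any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$, with residue field $\F_q$ and ramification
index $e$, and an integer $n=d+1\geq2$. Let $C$ be a completed algebraic closure
of $K$, with residue field $k$. Put $G=\GL_n(K)$ and let $D$ be the central
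division algebra over $K$ of invariant $1/n$, with uniformizer $\Pi$.
Drinfeld's space $\HH=\HH^d_C$ carries a tower of coverings with group
$\O_D^*$. We write $\Sigma\to\HH$ for its first layer, whose group is
$\O_D^*/(1+\Pi\O_D)=\F_{q^n}^*$.

Colmez, Dospinescu and Nizio\l{} \cite{CDN2} described
$H^j_{\eet}(\HH,\Z_p)$ by means of generalized Steinberg representations.
Irreducible Galois representations of dimension $n$ appear only in the
coverings. For $\GL_2(\Q_p)$, these realize the $p$-adic local Langlands
correspondence \cite{CDN1,CDN3}. In general, Scholze \cite{Sch} used the tower
to attach to an admissible mod $p$ representation $\pi$ of $G$ a complex $S\pi$,
whose cohomology groups $S^j\pi$ are admissible representations of $D^*$ with a
Galois action. They have rarely been computed for $n\geq3$.

We assume throughout that
$$p>6en^3,\qquad\text{and we put}\qquad
\eps=\frac{ep}{(p-1)^2},\quad \delta=(2n^2+2)\eps .$$
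Fix a finite field $\F\subset k$ and an $\F_q$-embedding
$\omega:\F_{q^n}\to\F$. To a character $\chi=\omega^r$ of $\F_{q^n}^*$ we
attach the $n$ points
$$\alpha_i(\chi)=\frac{rq^i}{q^n-1}\in{\bf R}/\Z,\qquad i\in\Z/n .$$
Let $m(\chi)$ be the largest size of a set of indices whose points are pairwise
at distance $\leq\delta$. We call $\chi$ {\em generic} if $m(\chi)=1$. For
$K=\Q_p$, this says roughly that the base $p$ digits of $r$ are more than
$2n^2+2$ apart modulo $p$. A generic $\chi$ defines an irreducible cuspidal
representation $R(\chi)$ of $\GL_n(\F_q)$ in characteristic $0$
(Section~\ref{geom}).

Our main result is the following.

\begin{theorem}\label{main}
Let $\chi$ be generic. There are smooth $k$-representations
$L_0(\chi),\dots,L_d(\chi)$ of $\GL_n(\O_K)$, each having the same
semisimplification as the reduction of $R(\chi)$, and, for every $j\in\Z$, an
isomorphism
$$\Ext^{d+j}_{\O_D^*}(\chi,S\pi)\otimes_{\F}k\simeq
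\bigoplus_{i=0}^{d}\Ext^j_{\GL_n(\O_K)}(L_i(\chi),\pi\otimes_\F k),$$
functorial in the admissible smooth $\F$-representation $\pi$ of $G$.
\end{theorem}

No genericity or global origin is required of $\pi$. The group on the left is
the abutment of $\Ext^a_{\O_D^*}(\chi,S^b\pi)$, so we get at once:

\begin{corollary}
Let $\chi$ be generic and $\pi$ admissible.
\begin{enumerate}
\item If the first nonzero $S^j\pi$ has $j<d$, its $\O_D^*$-socle does not
contain $\chi$.
\item If $S^j\pi=0$ for $j<d$, the multiplicity of $\chi$ in the socle of
$S^d\pi$ is $\sum_i\dim\Hom_{\GL_n(\O_K)}(L_i(\chi),\pi\otimes k)$.
\item If $\pi$ is injective over $\GL_n(\O_K)$, then
$\Ext^j_{\O_D^*}(\chi,S\pi)$ vanishes for $j\neq d$. For $j=d$ its dimension is
$n\sum_\sigma[\overline{R(\chi)}:\sigma]\dim\Hom(\sigma,\pi\otimes k)$, where
$\sigma$ runs over the Serre weights.
\end{enumerate}
\end{corollary}

By functoriality, the isomorphism of Theorem~\ref{main} respects any algebra of
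endomorphisms of $\pi$, for instance a global Hecke algebra.

Our second result concerns $\Sigma$ itself and all characters.

\begin{theorem}\label{integral}
For every $\chi$,
$$H^j_{\eet}(\Sigma,\F)^\chi=0\quad\text{and}\quad
H^j_{\eet}(\Sigma,W(\F))^\chi=0\qquad\text{for } j<n-m(\chi),$$
and $H^{n-m(\chi)}_{\eet}(\Sigma,W(\F))^\chi$ is torsion-free. In particular,
the generic part of the integral cohomology vanishes below degree $d$ and is
torsion-free in degree $d$.
\end{theorem}

For $\Q_\ell$-coefficients, $\ell\ne p$, this vanishing holds with $\delta=0$
\cite{Boy,Dat}. Modulo $p$, one cannot take $\delta=0$ when $d\geq2$. Indeed the
second covering gives nonzero classes in $H^1_{\eet}(\Sigma,\F)$ \cite{Ta}, for
one of the characters $\omega^{\pm(q-1)}$, whose points $\alpha_i$ are distinct.

For $d=1$ and $K=\Q_p$, the covering $\Sigma$ was studied by Teitelbaum
\cite{Te} and Pan \cite{Pan}. In any dimension, the cuspidal parts of its
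$\ell$-adic and rational de Rham cohomologies were computed locally by Wang
\cite{Wa} and Junger \cite{Ju}. For $\GL_2(\Q_p)$, much is known about $S\pi$
\cite{Lu,Pas,HW}. Global versions of the link between weights of $\O_D^*$ and
cuspidal types go back to Gee--Savitt \cite{GS}. Torsion vanishing under
conditions at $p$ was proved for Shimura varieties in \cite{LS,EG}.

\medskip\noindent
{\em Scholze's functor and coherent cohomology.}
Let $Y$ be the special fiber of the semistable model of $\HH$, let $\Omega^j$ be
its sheaves of logarithmic forms, and let $G^0=\{g\in G:\det g\in\O_K^*\}$.
Underlying both theorems is a comparison that needs no genericity.

\begin{theorem}\label{comp}
There is a $G^0$-equivariant complex $\sC$ on $Y$ with cohomology sheaves
$\Omega^j$ and, for every $\chi$, an equivariant line bundle $\sL_\chi$ on $Y$,
such that, functorially in the admissible representation $\pi$,
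$$\Ext^j_{\O_D^*}(\chi,S\pi)\otimes_\F k\simeq
H^j_{G^0}(Y,\sC\otimes\sL_\chi\otimes_\F\pi).$$
\end{theorem}

\noindent
{\em Outline of the proofs.}
Following Faltings \cite{Fa}, the nearby cycles of $\O^+/p$ are differential
forms up to small torsion. When $p$ is large, this error is harmless for
comparing two {\em free} modules over a thick enough quotient of $\O_C$. On the
\'etale side, freeness is Scholze's primitive comparison theorem. On the coherent
side, we have to descend the whole complex of nearby cycles to $k$,
equivariantly. As in \cite{DI,AS}, this complex is a symmetric power of its
truncation in degrees $\le1$, so it depends on a single extension class. That
class is Galois invariant, and the Ax--Sen--Tate theorem descends it.

Twisting by $\chi$ introduces a parabolic line bundle with weights
$\alpha_i(\chi)$. Modulo a suitable power of a uniformizer, it splits along the
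components of $Y$ whose weights are far apart. For generic $\chi$ we are left
with one complex for each vertex of the building. Vanishing on affinoids and
Serre duality put it in degree $d$.

\begin{remark}
These results do not compute $S\pi$ as a representation of $D^*$: the method
sees only the tame layer of the tower, and it needs $p$ large. The isomorphisms
are functorial but not canonical. We determine neither the Galois action nor the
extensions between the constituents of $L_i(\chi)$.
\end{remark}

\noindent
{\em Notation and conventions.}
Let $\varpi$ be a uniformizer of $K$, normalize $v(\varpi)=1$, and fix compatible
powers $\varpi^a\in C$, $a\in\Q$. Let $\m\subset\O_C$ be the maximal ideal;
``almost'' refers to $\m$. For rational $0<\eta\le1$, the ring
$\Lambda_\eta=\O_C/\varpi^\eta$ is a $k$-algebra. Let $\breve K\subset C$ be the
completed maximal unramified extension and $I_K$ the inertia group. Fix
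$\lambda\in\O_C$ with $\lambda^{p-1}=-p$, and put $\eta_0=1-2\eps$.
Since $\eps<e/(p-2)$, we have
\begin{equation}\label{ineq}
v(\lambda)=v(\zeta_p-1)<\eps,\qquad (5n^2+2)\eps<1/n,\qquad p>2d.
\end{equation}
Characters are lifted to characteristic $0$ by Teichm\"uller representatives.

\section{Preliminaries}

\subsection{Isomorphisms up to small torsion}\label{small}
A {\em $c$-isogeny} between two $\O_C$-modules is a pair of maps in opposite
directions whose two composites are $\varpi^c$. Exponents add under composition.
Suppose that the kernel and cokernel of $f$ are killed by $\varpi^a$. Then
$y\mapsto\varpi^ax$, where $f(x)=\varpi^ay$, completes $f$ to a $2a$-isogeny,
functorially in $f$.

\begin{lemma}\label{iso}
Let $F,F'$ be additive functors from an essentially small additive category to
$k$-vector spaces, the values of $F'$ being finite dimensional. If there is a
functorial $c$-isogeny between $F\otimes_k\Lambda_\eta$ and
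$F'\otimes_k\Lambda_\eta$ with $c<\eta$, then $F\simeq F'$.
\end{lemma}

\begin{proof}
Suppose that multiplication by $\varpi^c$ on $\Lambda_\eta^r$ factors through
$\Lambda_\eta^{r'}$. Then $\Lambda_{\eta-c}^r$ is a finitely generated submodule
of a module with $r'$ generators. As $\O_C$ is a valuation ring, $r\le r'$.
Hence $\dim F(x)=\dim F'(x)$ for every object $x$.

Let $A$ be the $k$-algebra generated by ${\rm End}(x)$ acting on
$F(x)\oplus F'(x)$. The same argument gives
$\dim\Hom_A(M,F(x))=\dim\Hom_A(M,F'(x))$ for all finite dimensional $A$-modules
$M$. By Auslander's theorem \cite{Bo}, this implies that $F(x)\simeq F'(x)$ as
$A$-modules.

Taking for $x$ a direct sum, we see that $F$ and $F'$ are isomorphic on each full
subcategory with finitely many objects. The sets of such isomorphisms form a
filtered inverse system of nonempty torsors under algebraic groups over $k$.
Its limit is nonempty, by \cite[III, \S7, Th.~1]{Bou} applied to the cosets of
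closed subgroups.
\end{proof}

\subsection{The first covering}\label{geom}
Let $\X$ be Deligne's semistable model of $\HH$ over $\O_{\breve K}$, with special
fiber $Y$. The components $B_v$ of $Y$ are smooth, projective, and indexed by the
vertices of the building. Vertices have types in $\Z/n$. The group $G^0$ acts
transitively on the simplices of a given type, with compact open stabilizers
$G_\sigma$. Let $Y_i$ be the disjoint union of the $B_v$ of type $i$, and put
$B_\sigma=\bigcap_{v\in\sigma}B_v$. We have
$\Omega^1|_{B_v}=\Omega^1_{B_v}(\log\partial)$, where $\partial$ is cut out by the
other components. The dualizing sheaf of $Y$ is $\Omega^d$.

Each chamber defines an affine chart of $\X$, open in
${\rm Spf}\,\O_{\breve K}\langle t_0,\dots,t_d\rangle/(t_0\cdots t_d-\varpi)$,
on which $t_i$ is an equation of $Y_i$. We call principal opens of these charts
{\em small}. Let $\mathfrak U_\sigma\supset B_\sigma$ be the union of the charts of
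the chambers containing $\sigma$, and $U_\sigma\subset\HH$ its generic fiber.
For a vertex $v$ of type $i$, the space $U_v$ is the affinoid defined by
$|\varpi\ell/\ell'|\le1$. Here $\ell,\ell'$ are the linear forms that are
unimodular for $v$, and finitely many suffice. On $U_v$,
\begin{equation}\label{max}
|t_i|=\max_{\ell,\ell'}|\varpi\ell/\ell'| .
\end{equation}
In general $U_\sigma=\bigcap_{v\in\sigma}U_v$. It is a rational subset of a
polyannulus of dimension $d$.

The covering $\Sigma$ is defined over $\breve K$ and is $G^0$-equivariant. It
parametrizes the nonzero points of the $\Pi$-torsion of Drinfeld's universal
special formal module \cite{Dr}. This torsion is an $\F_{q^n}$-vector space
scheme, and $\Pi$ vanishes on the graded pieces of the Lie algebra along the
divisors $Y_i$. Raynaud's classification \cite{Ra} therefore gives, Zariski
locally on $\X$, an equation
$$y^{q^n-1}=u\prod_it_i^{q^{s(i)}}$$
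for $\Sigma$. Here $u$ is a unit, $s:\Z/n\to\{0,\dots,d\}$ is a fixed bijection,
and $\F_{q^n}^*$ acts on $y$ by $\omega^{\pm1}$. So the $\chi$-eigenfunctions on
$\Sigma$ form a line bundle $\sN$ over $\breve K$ with local generators $z$
satisfying
\begin{equation}\label{z}
|z|=\prod_i|t_i|^{\alpha_i},\qquad \alpha_i\in\tfrac1{q^n-1}\Z .
\end{equation}
Modulo $\Z$, the $\alpha_i$ are the $\alpha_i(\chi)$ up to order and a common sign.
For $\chi^{-1}$ we use $z^{-1}$ and $-\alpha_i$.

Over $B_v\setminus\partial$, the reduction of $\Sigma$ is an \'etale
$\F_{q^n}^*$-torsor ${\rm DL}_v$. It is the Coxeter Deligne--Lusztig variety of
$\GL_n(\F_q)$ \cite{Wa}. If the $\chi^{q^i}$ are distinct, then
$H^*_c({\rm DL}_v,\overline\Q_\ell)^\chi$ sits in degree $d$ and is irreducible
and cuspidal \cite{DL}. We define $R(\chi)$ as its dual for the standard vertex
$v_0$, identifying $\overline\Q_\ell$ with $\overline\Q_p$. One has
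$R(\chi^q)\simeq R(\chi)$.

\subsection{Equivariant sheaves and Scholze's functor}\label{equiv}
Equivariant Zariski sheaves on $Y$ are assumed {\em smooth}: sections over
quasi-compact opens have open stabilizers. We write $H^j_{G^0}(Y,-)$ for their
cohomology. Let $I\subset\Z/n$ be the type of a simplex $\sigma$. For $\sG$
supported on $\bigcap_{i\in I}Y_i$, Shapiro's lemma gives
\begin{equation}\label{shapiro}
\rg_{G^0}(Y,\sG)=\rg(G_\sigma,\rg(B_\sigma,\sG)).
\end{equation}
By Mayer--Vietoris for the closed cover $(Y_i)$, the functors $H^j_{G^0}(Y,-)$
therefore commute with direct sums.

We use the equivariant \'etale sites of \cite[\S2]{Sch}. Specialization defines a
morphism $\nu$ from $(\HH/G^0)_{\eet}$ to the topos of equivariant sheaves on $Y$.
For $U$ affinoid, $H^j(U,-)$ is the colimit of the $H^j((U/G')_{\eet},-)$ over small
compact open subgroups $G'$ ({\em loc.\ cit.}). Hence $\R\nu_*$ commutes with
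forgetting the action. It also commutes with tensoring by a smooth
representation.

Let $M^0$ be the height zero part of the tower at infinite level. By the
Faltings--Fargues isomorphism \cite[Th.~7.2.3]{SW}, it is both an $\O_D^*$-torsor
over $\HH$ and a $G^0$-torsor over $\mathbb P^d_C$. Descent identifies the topoi of
$(\HH/G^0)_{\eet}$ and $(\mathbb P^d_C/\O_D^*)_{\eet}$, together with their sheaves
$\O^+/p$. The constant equivariant sheaf $\pi$ corresponds to Scholze's sheaf
$\sF_\pi$, and $S^j\pi=H^j_{\eet}(\mathbb P^d_C,\sF_\pi)$. Let $\sF_\chi$ be the
$\chi$-part of the direct image of $\F$ under $\Sigma\to\HH$. The groups of the
introduction are
$$\Ext^j_{\O_D^*}(\chi,S\pi):=
H^j((\mathbb P^d_C/\O_D^*)_{\eet},\chi^{-1}\otimes\sF_\pi)
=H^j((\HH/G^0)_{\eet},\sF_\chi\otimes\pi).$$

For admissible $\pi$, Scholze \cite[\S3]{Sch} proves that $S^j\pi$ is admissible
and that $S^j\pi\otimes\O_C/p\to H^j(\mathbb P^d_C,\sF_\pi\otimes\O^+/p)$ is an
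almost isomorphism. It follows that the above groups are finite, and that
\begin{equation}\label{prim}
\Ext^j_{\O_D^*}(\chi,S\pi)\otimes_\F\Lambda_\eta\to
H^j_{G^0}\big(Y,\R\nu_*(\sF_\chi\otimes_\F\O^+/\varpi^\eta)\otimes_\F\pi\big)
\end{equation}
is an almost isomorphism. To see this, apply Hochschild--Serre, take the summand
given by $\F\subset k$, and use the periodic resolution
$0\to\Lambda_\eta\to\O_C/p\to\O_C/p\to\cdots$.

\section{Nearby cycles with tame coefficients}

\subsection{The parabolic line bundle}
Let $\sE$ be the $\chi$-part of the direct image of $\O^+_\Sigma$ on $\HH_{\eet}$.
It is an invertible $\O^+$-module, and
$\sE/\varpi^\eta=\sF_\chi\otimes_\F\O^+/\varpi^\eta$. Put $\sP=\nu_*\sE$.

Let ${\rm Spf}\,R$ be a small open of $\X_{\O_C}$ on which $z$ is defined. Adjoining
$(q^n-1)$-th roots of the $t_i$, with product the chosen root of $\varpi$, gives a
semistable $R$-algebra $R'$. It is the ring of power-bounded functions on its
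generic fiber. So $\sP(R)$ consists of the invariants in $zt^{-\alpha}R'$. It is
thus obtained by completed localization from the monomial module
\begin{equation}\label{basis}
\widehat{\bigoplus}_{b\in\Z^n/\Z(1,\dots,1)}\O_C\,e_b,\qquad
e_b=\varpi^{-\min_i(b_i+\alpha_i)}zt^b .
\end{equation}

For $a\in\Q$, let $\sL_a$ be the sheaf on $\X$ of sections of $\sN$ of norm
$\le|\varpi|^{-a}$. It is an equivariant line bundle, locally generated by
$z\prod_it_i^{-\lfloor a+\alpha_i\rfloor}$. It increases with $a$ and jumps
exactly at the points of $-\alpha_i+\Z$. Choose $a$ such that $(a,a+1/n)$
contains no jump, and put $\sL_\chi=\sL_a|_Y$. Since
$\lfloor1-x\rfloor=-\lfloor x\rfloor$ for $x\notin\Z$, the bundle $\sL_\chi^{-1}$
is a possible choice of $\sL_{\chi^{-1}}$. Put also
$\sM_i=\sM_i(\chi)=\sL_{-\alpha_i}|_{Y_i}$.

\begin{lemma}\label{parab}
\begin{enumerate}
\item There is an equivariant $(1-\frac1n)$-isogeny between
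$\sL_\chi\otimes_k\Lambda_\eta$ and $\sP/\varpi^\eta$.
\item If the $\alpha_i$ are pairwise at distance $\ge\eta$ in ${\bf R}/\Z$, then,
equivariantly,
$$\sP/\varpi^\eta\simeq\bigoplus_i\sM_i\otimes_k\Lambda_\eta,\qquad
\sM_i(\chi)\otimes\sM_i(\chi^{-1})\simeq\O_{Y_i}(-\partial).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e_b\in\varpi^{a'}\sL_{a'}$ for the jump $a'=-\min_i(b_i+\alpha_i)$.
Translating $b$, we may assume that $a'\in[a-1+\frac1n,a]$. Hence
$$\varpi^a\sL_a\widehat\otimes\O_C\subset\sP\subset
\varpi^{a-1+1/n}\sL_a\widehat\otimes\O_C,$$
which gives (1).

In (2), the kernel of $\sL_{-\alpha_i}\to\sM_i$ is $\sL_{-\alpha_i-\eta}$. So
multiplication by $\varpi^{-\alpha_i}$ induces a map
$\sM_i\otimes\Lambda_\eta\to\sP/\varpi^\eta$. It sends the monomial basis of
$\sM_i$ bijectively to the $e_b$ whose minimum is attained at $i$. Each $b$ has
exactly one such index, so the sum of these maps is an isomorphism. The last
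formula follows from $\lfloor x\rfloor+\lfloor-x\rfloor=-1$ for $x\notin\Z$.
\end{proof}

\subsection{The local computation}\label{local}
Fix a basis of $\Z_p(1)$. Let $V$ be the generic fiber over $C$ of a small open.
We recall the following from \cite[\S3 and Th.~4.11]{CK}; see also
\cite[\S\S2--3]{CDN2}. The torsion of $H^1(V,\widehat\O^+)$ is killed by
$\lambda$. The quotient by it is canonically the module of integral logarithmic
$1$-forms twisted by $\Z_p(-1)$, the Kummer class $[t_i]$ corresponding to
${\rm dlog}\,t_i$. Multiplying by $\lambda$ and reducing, we obtain an equivariant
$\O_Y$-linear map
$$\kappa:\Omega^1\to\R^1\nu_*(\O^+/\varpi),\qquad
\kappa({\rm dlog}\,t_i)=\lambda[t_i].$$
The group $I_K$ acts on $\lambda$ by a character congruent modulo $p$ to the
cyclotomic one. So the image of $\kappa$ is fixed by $I_K$.

\begin{lemma}\label{loc}
The map $\Omega^j\otimes_{\O_Y}\sP/\varpi^\eta\to\R^j\nu_*(\sE/\varpi^\eta)$ given
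by $\kappa$ and cup products has kernel killed by $\m\lambda^j$ and cokernel
killed by $\m\lambda^{j+1}$. Its target is almost zero for $j>d$.
\end{lemma}

\begin{proof}
Adjoining all roots of the $t_i$ gives an affinoid perfectoid cover
${\rm Spa}(R_\infty[\frac1p],R_\infty)$ of $V$, with group
$\Delta=\widehat\Z(1)^d$. So $\rg(V,\sE/\varpi^\eta)$ is almost
$\rg(\Delta,M)$, where $M=zt^{-\alpha}R_\infty/\varpi^\eta$. The grading by
monomials gives $M=\bigoplus_\psi M_\psi$, indexed by the finite order characters
$\psi:\Delta\to\O_C^*$, with $M_1=\sP(R)/\varpi^\eta$.

The cohomology of $M_\psi$ is killed by every $\psi(\gamma)-1$. If $\psi\ne1$, one
of these divides $\lambda$. The cohomology of $M_1$ is the tensor product of $M_1$
with the exterior algebra on $[t_1],\dots,[t_d]$. Our map is $\lambda^j$ times an
isomorphism onto this summand. Finally, $\Delta$ has cohomological dimension $d$.
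\end{proof}

\subsection{Descent to the residue field}
Put $A_\eta=\R\nu_*(\O^+/\varpi^\eta)$. It is an algebra in the derived category
of equivariant $\O_Y$-modules, and $I_K$ acts on it $\O_Y$-linearly.

\begin{proposition}\label{descent}
There is an equivariant complex $\sC$ of $\O_Y$-modules with
$H^j(\sC)=\Omega^j$, and a morphism $\sC\to A_{\eta_0}$ inducing
$\wedge^j\kappa$. After forgetting the action, $\sC$ is locally
$\bigoplus_j\Omega^j[-j]$, and there is a perfect pairing
$\sC\otimes\sC\to\Omega^d[-d]$.
\end{proposition}

\begin{proof}
The sheaf $H^0(A_\eta)$ is an extension of
$(\R^1\nu_*\widehat\O^+)[\varpi^\eta]$ by $\O_Y\otimes\Lambda_\eta$. Passing from
$\eta=1$ to $\eta=1-\eps$ multiplies the torsion term by $\varpi^\eps$, which
kills it. So $H^0(A_1)\to H^0(A_{1-\eps})$ lands in
$\O_Y\otimes\Lambda_{1-\eps}$. Consider the composite
$$o:\ \Omega^1\xrightarrow{\ \kappa\ }H^1(A_1)\to H^0(A_1)[2]\to
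\O_Y\otimes\Lambda_{1-\eps}[2].$$
By Section~\ref{equiv}, it is an element of
$H^2_{G^0}(Y,(\Omega^1)^\vee)\otimes_k\Lambda_{1-\eps}$. It is fixed by $I_K$,
which acts through the second factor.

Ax's theorem \cite{Ax} says that an algebraic element $x$ with
$v(\sigma x-x)\ge a$ for all $\sigma\in I_K$ is congruent modulo
$\varpi^{a-\eps}$ to an element of $\breve K$. Apply it to the coordinates of $o$
in a $k$-basis. We find that $o\equiv o_0\otimes1$ modulo $\varpi^{\eta_0}$, with
$o_0\in H^2_{G^0}(Y,(\Omega^1)^\vee)$. Let $\O_Y\to E\to\Omega^1[-1]$ be the
triangle of class $o_0$.

Pull back $\tau_{\le1}A_1$ along $\kappa$, and push out along
$H^0(A_1)\to\O_Y\otimes\Lambda_{\eta_0}$. The resulting complex maps to
$A_{\eta_0}$. Its class is $o_0\otimes1$, so it receives a map from $E$. We get
a morphism $E\to A_{\eta_0}$ inducing the unit on $H^0$ and $\kappa$ on $H^1$.

For $r<p$, let ${\rm Sym}^rE$ be the image of the symmetrizing idempotent on
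$E^{\otimes r}$. Locally $E\simeq\O_Y\oplus\Omega^1[-1]$. Hence, for $d\le r<p$,
the complex ${\rm Sym}^rE$ is locally $\bigoplus_j\Omega^j[-j]$, and its $H^j$ is
canonically $\Omega^j$. Take $\sC={\rm Sym}^dE$, mapping to $A_{\eta_0}$ by
multiplication. The composite $\sC\otimes\sC\to{\rm Sym}^{2d}E\to\Omega^d[-d]$
induces the wedge product, so it is perfect.
\end{proof}

For $\eta\le\eta_0$, multiplication now gives an equivariant $\O_C$-linear
morphism
$$\Phi:\ \sC\otimes^{\rm L}_{\O_Y}\sP/\varpi^\eta\to\R\nu_*(\sE/\varpi^\eta).$$
We write $H^j_c(Y,-)$ for cohomology with quasi-compact supports.

\begin{corollary}\label{Phi}
Apply to $\Phi$ one of the functors $H^j(\mathfrak U,-)$ with $\mathfrak U$ open,
$H^j_c(Y,-)$, or $H^j_{G^0}(Y,-\otimes\pi)$. The kernel and cokernel of the
resulting map are killed by $\varpi^{n^2\eps}$.
\end{corollary}

\begin{proof}
We have $\sum_{j=0}^d(2j+1)=n^2$. By Lemma~\ref{loc} and the hypercohomology
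spectral sequence, each cohomology group of the cone of $\Phi$ is killed by
$\m\lambda^{n^2}$. This ideal contains $\varpi^{n^2\eps}$.
\end{proof}

\section{Integral $p$-adic \'etale cohomology of the first covering}

\subsection{Vanishing on affinoids}
Fix a rational $0<\eta\le1$. The $t_i^\eta\O^+$ are invertible ideals on
$\HH_{\eet}$, with product $\varpi^\eta\O^+$. For $J\subset\Z/n$, put
$\sE(-J)=\prod_{i\in J}t_i^\eta\cdot\sE$.

\begin{lemma}\label{artin}
Let $\sigma$ be a simplex whose type contains $J$. Then
$H^j(U_\sigma,\sE(-J)/\varpi^\eta)$ is almost zero for $j>d$.
\end{lemma}

\begin{proof}
Pull $U_\sigma$ back to $\Sigma$ and extract the $p$-power roots of the coordinates
of the ambient polyannulus. We get an affinoid perfectoid $\widetilde U$ on which
$\sE$ is trivial. Its group $\Z_p^d\times\F_{q^n}^*$ has $p$-cohomological
dimension $d$. So it suffices to show that $\sI/\varpi^\eta$ is almost acyclic on
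$\widetilde U$, where $\sI=\prod_{i\in J}t_i^\eta\O^+$.

Let $w$ be the coordinate on the perfectoid affine line, and let
$f:Z\to\widetilde U$ be the family of discs $|w|\prod_{i\in J}|t_i|^\eta\le1$.
By \eqref{max}, $Z$ is a rational subset of the product of $\widetilde U$ with a
closed perfectoid disc. So it is affinoid perfectoid. The map
$$\bigoplus_{s\in\Z[1/p],\ s\ge0}(\sI^s/\varpi^\eta)\,w^s\to
\R f_*(\O^+/\varpi^\eta)$$
is an almost isomorphism, since the geometric fibers of $f$ are perfectoid discs.
Thus $H^j(\widetilde U,\sI/\varpi^\eta)$ is almost a summand of
$H^j(Z,\O^+/\varpi^\eta)$, which is almost zero for $j>0$.
\end{proof}

\subsection{Vanishing on the special fiber}

\begin{proposition}\label{van}
We have $H^j_c(Y,\sC\otimes\sL_\chi)=0$ for $j\ge d+m(\chi)$, and
$H^j(Y,\sC\otimes\sL_\chi)=0$ for $j\le d-m(\chi)$.
\end{proposition}

\begin{proof}
Put $m=m(\chi)$. Choose a rational $\eta\in(\delta,1]$ such that every distance
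between the $\alpha_i$ that exceeds $\delta$ is $\ge\eta$. For
$\varnothing\ne I\subset\Z/n$, let
$$\sK_I=\sE\otimes\bigotimes_{i\in I}[\,t_i^\eta\O^+\to\O^+\,],$$
in degrees $-|I|,\dots,0$. Write each $t_i^\eta\O^+$ as the fiber of
$\O^+\to\O^+/t_i^\eta$ and take the tensor product. This filters
$\sE/\varpi^\eta$, with graded pieces $\bigoplus_{|I|=s}\sK_I[1-s]$ for
$1\le s\le n$.

{\em The case $|I|\le m$.} The complex $\R\nu_*\sK_I$ is supported on the disjoint
union of the $B_\sigma$ of type $I$. So
$H^j_c(Y,\R\nu_*\sK_I)=\bigoplus_\sigma H^j(U_\sigma,\sK_I)$. Each summand is killed
by $\varpi^\eta$, and therefore injects into
$H^j(U_\sigma,\sK_I\otimes^{\rm L}\Lambda_\eta)$. By Lemma~\ref{artin}, it is almost
zero for $j>d$. Hence $\sK_I[1-|I|]$ contributes almost nothing in degrees
$\ge d+m$.

{\em The case $|I|>m$.} There are $i,i'\in I$ with $\alpha_i,\alpha_{i'}$ at
distance $\ge\eta$. Compute $\R\nu_*\sK_I$ as in Lemma~\ref{loc}. The cohomology of
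the parts with $\psi\neq1$ is killed by $\lambda$. We claim that the part with
$\psi=1$ is acyclic. By flat base change, we may check this on each monomial
$zt^b$. Its coefficients in $\nu_*\sE(-J)$ form the fractional ideal of valuation
$$-\min_l\big(b_l+\alpha_l-\eta\,{\bf 1}_J(l)\big).$$
After possibly exchanging $i$ and $i'$, we have
$b_i+\alpha_i-\eta\ge b_{i'}+\alpha_{i'}$. Then adding $i$ to $J$ never changes the
minimum, which proves the claim. So the cohomology sheaves of $\R\nu_*\sK_I$ are
killed by $\m\lambda$, and are almost zero outside the degrees $1-n,\dots,d$.
Therefore $\m\lambda^{2n-1}$ kills $H^*_c(Y,\R\nu_*\sK_I)$.

Let $j\ge d+m$ and $c=2n^2\eps<\eta$. Combining the $n$ graded pieces, we see that
$\varpi^c$ kills $H^j_c(Y,\R\nu_*(\sE/\varpi^\eta))$. Put
$M^j=H^j_c(Y,\R\nu_*\sE)$. Then $\varpi^c$ kills $M^j/\varpi^\eta$ and
$M^{j+1}[\varpi^\eta]$. So $\varpi^cM^j$ is divisible, and $\varpi^c$ kills all the
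torsion of $M^{j+1}$. It follows that $\varpi^{2c}$ kills
$H^j_c(Y,\R\nu_*(\sE/\varpi^{\eta_0}))$.

By Lemma~\ref{parab}(1) and Corollary~\ref{Phi}, the free module
$H^j_c(Y,\sC\otimes\sL_\chi)\otimes_k\Lambda_{\eta_0}$ is killed by
$\varpi^{1-1/n+5n^2\eps}$. The exponent is $<\eta_0$ by \eqref{ineq}, so this module
is zero.

For the second assertion, apply Grothendieck duality to the finite unions of
components of $Y$ and pass to the limit. With the pairing of
Proposition~\ref{descent}, this identifies $H^j(Y,\sC\otimes\sL_\chi)$ with the dual
of $H^{2d-j}_c(Y,\sC\otimes\sL_\chi^{-1})$. Now use the first assertion for
$\chi^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{integral}}
Let $j\le d-m(\chi)$. By Proposition~\ref{van}, Lemma~\ref{parab}(1) and
Corollary~\ref{Phi}, the group $H^j(\HH,\sE/\varpi^{\eta_0})$ is killed by
$\varpi^c$, where $c=1-\frac1n+n^2\eps<\eta_0$.

On the pro-\'etale site, put $\sE^\flat=\sF_\chi\otimes_\F\widehat\O^{\flat+}$.
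Choose $\tau\in\O_C^\flat$ of valuation $1$, with its rational powers. Then
$\sE^\flat/\tau^{\eta_0}=\sE/\varpi^{\eta_0}$. The module $N^j=H^j(\HH,\sE^\flat)$ is
derived $\tau$-complete, and $\tau^cN^j=\tau^{\eta_0}N^j$. So $\tau^cN^j$ is divisible
and derived complete, hence zero.

Let $\varphi$ be the $|\F|$-power Frobenius. For all $a\ge0$ there are compatible
Artin--Schreier sequences
$$0\to\sF_\chi\to\tau^{-a}\sE^\flat\xrightarrow{1-\varphi^{-1}}
\tau^{-a}\sE^\flat\to0 .$$
The inclusion $\tau^{-a}\sE^\flat\subset\tau^{-a-1}\sE^\flat$ is zero on cohomology in
degrees $\le d-m(\chi)$. Comparing $a=0$ with $a=1$, we see that every class in
$H^j(\HH,\sF_\chi)$ comes from $H^{j-1}(\HH,\tau^{-1}\sE^\flat)$. Comparing $a=1$ with
$a=2$, we see that it is zero. Thus $H^j_{\eet}(\Sigma,\F)^\chi=0$.

The complex
$\rg_{\eet}(\Sigma,W(\F))^\chi=\R\varprojlim_s\rg_{\eet}(\Sigma,W_s(\F))^\chi$ is
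derived $p$-complete, and its reduction lies in degrees $\ge n-m(\chi)$. So it lies
in these degrees too, and its cohomology in degree $n-m(\chi)$ has no $p$-torsion.
\qed

\begin{corollary}
Let $\Gamma\subset G^0$ be discrete, cocompact and torsion-free. Then
$H^j_{\eet}(\Gamma\backslash\Sigma,\F)^\chi=0$ for $|j-d|\ge m(\chi)$. If $\chi$ is
generic, $H^*_{\eet}(\Gamma\backslash\Sigma,W(\F))^\chi$ is free, concentrated in
degree $d$, and equal to the $\Gamma$-invariants of $H^d_{\eet}(\Sigma,W(\F))^\chi$.
\end{corollary}

\begin{proof}
Use the Hochschild--Serre spectral sequence, and Poincar\'e duality on the smooth
projective variety $\Gamma\backslash\Sigma$.
\end{proof}

\section{The Jacquet--Langlands functor at tame level}

\subsection{Proof of Theorem \ref{comp}}
Let $\eta\le\eta_0$ and let $c>2n^2\eps$ be rational. By \eqref{prim},
Corollary~\ref{Phi} and Section~\ref{small}, there is a $c$-isogeny, functorial in
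$\pi$, between
\begin{equation}\label{key}
\Ext^j_{\O_D^*}(\chi,S\pi)\otimes_\F\Lambda_\eta\qquad\text{and}\qquad
H^j_{G^0}(Y,\sC\otimes^{\rm L}\sP/\varpi^\eta\otimes\pi).
\end{equation}
Take $\eta=\eta_0$. By Lemma~\ref{parab}(1), the second module is functorially
$(1-\frac1n)$-isogenous to
$H^j_{G^0}(Y,\sC\otimes\sL_\chi\otimes\pi)\otimes_k\Lambda_{\eta_0}$.
By \eqref{ineq}, we can choose $c$ with $c+1-\frac1n<\eta_0$.
Lemma~\ref{iso} concludes the proof. \qed

\subsection{The contribution of a vertex}
From now on $\chi$ is generic, and $\eta$ is the smallest distance between the
$\alpha_i$. Thus $\delta<\eta\le\frac12<\eta_0$. Let $v$ be a vertex of type $i$.

\begin{proposition}\label{vertex}
The complex $\rg(B_v,\sC\otimes\sM_i)$ is concentrated in degree $d$. Its
cohomology $V_v$ is a smooth representation of $G_v$ with the same
semisimplification as the reduction of $H^d_c({\rm DL}_v,\overline\Q_\ell)^\chi$.
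\end{proposition}

\begin{proof}
By Lemma~\ref{parab}(2), the free module
$H^j(B_v,\sC\otimes\sM_i)\otimes\Lambda_\eta$ is a summand of
$H^j(\mathfrak U_v,\sC\otimes^{\rm L}\sP/\varpi^\eta)$. For $j>d$, it is killed by
$\m\varpi^{n^2\eps}$, by Corollary~\ref{Phi} and Lemma~\ref{artin} with
$J=\varnothing$. So it is zero.

The canonical bundle of $B_v$ is $\Omega^d|_{B_v}(-\partial)$. By
Proposition~\ref{descent} and Lemma~\ref{parab}(2), Serre duality pairs
$H^j(B_v,\sC\otimes\sM_i(\chi))$ perfectly with
$H^{2d-j}(B_v,\sC\otimes\sM_i(\chi^{-1}))$. This gives the vanishing for $j<d$.

In the Grothendieck group we now have
$$(-1)^d[V_v]=\sum_{a,b}(-1)^{a+b}
[H^a(B_v,\sM_i\otimes\Omega^b_{B_v}(\log\partial))],$$
and the terms on the right are representations of $\GL_n(\F_q)$. Let
$s\in\GL_n(\F_q)$ have order prime to $p$. By Donovan's Lefschetz--Riemann--Roch
formula \cite{Don}, the Brauer character of the right side at $s$ is
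$$\sum_Z\int_Z
\frac{{\rm ch}_s(\sM_i)\,{\rm ch}_s(\wedge_{-1}\Omega^1_{B_v}(\log\partial))\,
{\rm td}(T_Z)}{{\rm ch}_s(\wedge_{-1}N_Z^\vee)},$$
where $Z$ runs over the components of the fixed locus.

Since $s$ preserves types, it preserves each branch of $\partial$ at a fixed point.
Local eigen-coordinates then show that the fixed part of
$\Omega^1_{B_v}(\log\partial)|_Z$ has rank $\dim Z+h$, where $h$ is the number of
branches containing $Z$. The integrand is divisible by the top Chern class of this
fixed part, so it vanishes if $h>0$. If $h=0$, the moving part is $N_Z^\vee$, and
$Z$ contributes
$$\theta_Z\int_Zc_{\rm top}(T_Z(-\log\partial))=
\theta_Z\,{\rm eu}(Z\setminus\partial).$$
Here $\theta_Z$ lifts the eigenvalue of $s$ on $\sM_i|_Z$, and ${\rm eu}$ is the
Euler characteristic.

Away from $\partial$, the sheaf $\sM_i$ consists of the $\chi$-eigenfunctions on
${\rm DL}_v$. For $t\in\F_{q^n}^*$, the Lefschetz number of $(s,t)$ on ${\rm DL}_v$
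is the Euler characteristic of its fixed locus \cite[Th.~3.2]{DL}. Averaging against
$\chi^{-1}$, we find that the Lefschetz number of $s$ on
$H^*_c({\rm DL}_v,\overline\Q_\ell)^\chi$ is also
$\sum_Z\theta_Z\,{\rm eu}(Z\setminus\partial)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose a vertex $v_i=g_iv_0$ of each type $i$, with $g_i\in G$. By
Lemma~\ref{parab}(2), formula \eqref{shapiro} and Proposition~\ref{vertex},
$$H^{d+j}_{G^0}(Y,\sC\otimes^{\rm L}\sP/\varpi^\eta\otimes\pi)=
\bigoplus_iH^j(G_{v_i},V_{v_i}\otimes_\F\pi)\otimes_k\Lambda_\eta .$$
Since $\eta>\delta$, we can take $c<\eta$ in \eqref{key}. Lemma~\ref{iso} gives a
functorial isomorphism
$$\Ext^{d+j}_{\O_D^*}(\chi,S\pi)\otimes_\F k\simeq
\bigoplus_i\Ext^j_{G_{v_i}}(V_{v_i}^\vee,\pi\otimes_\F k).$$
Let $L_i(\chi)$ be $V_{v_i}^\vee$, transported to $G_{v_0}=\GL_n(\O_K)$ by $g_i$.
As $\pi$ is a representation of $G$, this is the required formula.

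It remains to identify the constituents. The element $g_i$, paired with a suitable
power of $\Pi$, acts on $\Sigma$. It carries ${\rm DL}_{v_0}$ to ${\rm DL}_{v_i}$ and
normalizes $\F_{q^n}^*$ through a power of $x\mapsto x^q$. Since
$R(\chi^q)\simeq R(\chi)$, Proposition~\ref{vertex} shows that $L_i(\chi)$ has the
same semisimplification as the reduction of $R(\chi)$. \qed

\end{document}
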